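# A stabilization of 4-manifolds that detects s-cobordism

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a closed smooth 4-manifold $B$ with the following property. Two closed smooth 4-manifolds, with arbitrary fundamental groups, are smoothly s-cobordant if and only if they become diffeomorphic after connected sum with the same number of copies of $B$. The same holds topologically, and every topological 4-manifold with vanishing Kirby–Siebenmann invariant becomes smoothable after such sums. As applications we find infinitely many homeomorphism types of closed smooth orientable 4-manifolds in one simple homotopy type, homeomorphic orientable 4-manifolds that are not smoothly h-cobordant, and smoothly h-cobordant 4-manifolds that are not s-cobordant.

## 1. Introduction

### Previous results

Brookman, Davis and Khan [BDK] classified the closed manifolds homotopy equivalent to $\mathbb{RP}^n\#\mathbb{RP}^n$. For $n=4$ there are infinitely many (see also [JK]). Kwasik and Schultz [KwS] found infinitely many manifolds homotopy equivalent to $L\times S^1$, for $L$ a lens space. Kasprowski, Powell and Ray [KPR] found 4-manifolds that are h-cobordant but not s-cobordant. These families are topological and are not known to be smoothable.

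Neither of the two established forms of 4-dimensional surgery provides smooth versions of them.

- Freedman–Quinn theory [FQ] is topological and needs a *good* fundamental group. The s-cobordism theorem fails smoothly [Do], and a recent preprint [O] reports that nonabelian free groups are not good.
- After connected sum with copies of $S^2\times S^2$, the s-cobordism theorem [W, Q] and smoothing theory [LS] hold for all groups. However, this stabilization reduces classification to bordism [Kr] and erases the distinctions above. It also identifies all smoothings of an orientable 4-manifold [Go].

We give a stabilization for which these theorems hold and which does not erase the s-cobordism class.

### New results

A *formal smoothing* of a topological manifold is a lift of its stable tangent microbundle from $B\mathrm{TOP}$ to $B\mathrm O$. A closed connected 4-manifold $X$ has one exactly when $\mathrm{ks}(X)=0$. A cobordism between formally smooth manifolds is *formally smooth* if the lifts extend over it. Write $kB$ for the connected sum of $k$ copies of $B$.

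**Theorem A.** *There is a closed, smooth, stably parallelizable 4-manifold $B$, admitting an orientation-reversing diffeomorphism, with the following properties. Let $X,X'$ be closed connected 4-manifolds, orientable or not, with arbitrary fundamental groups.*

1. *(s-cobordism theorem.) Smooth $X$ and $X'$ are smoothly s-cobordant if and only if $X\#kB$ and $X'\#kB$ are diffeomorphic for some $k$. The same holds in the topological category.*
2. *(Cancellation.) $X\#B$ and $X'\#B$ are h-cobordant if and only if $X$ and $X'$ are, and likewise for s-cobordism. This holds in the smooth, topological and formally smooth categories.*
3. *(Smoothing.) If $X$ is formally smooth, then for all large $k$ the resulting formal smoothing of $X\#kB$ is induced by a smooth structure.*
4. *(Realization of torsion.) If $X$ is smooth, each element of $\mathrm{Wh}(\pi_1X)$ is the torsion of a smooth h-cobordism on $X\#kB$ for some $k$.*

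**Theorem B.**

(a) *There are infinitely many closed smooth orientable 4-manifolds simple homotopy equivalent to $(\mathbb{RP}^3\times S^1)\#B$, no two of which are homeomorphic, or even topologically h-cobordant.*

(b) *There is a smooth manifold that is homeomorphic, but not smoothly h-cobordant, to $(S^3\times S^1)\#B$.*

(c) *For each $n$ there are $n$ closed smooth orientable 4-manifolds that are simple homotopy equivalent and smoothly h-cobordant, no two of which are s-cobordant, even topologically.*

(d) *Let $X_1,\dots,X_n$ be pairwise non-homeomorphic closed topological 4-manifolds with good fundamental groups and $\mathrm{ks}=0$. For all large $k$, the manifolds $X_i\#kB$ are smoothable and pairwise non-homeomorphic.*

The existence of examples as in (a), (b) and (c) is posed as open in [KPR, §1].

- For (a), the previously known smooth families were finite, though arbitrarily large [T].
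- For (b), the known examples were nonorientable [CS]. Ours is an orientable exotic pair detected by Rokhlin's theorem, without gauge theory.
- Part (c) answers negatively the question whether smoothly h-cobordant 4-manifolds are smoothly s-cobordant. This is part of [K3, Problem 4.18]. Kupers and Powell [KP] record it as open and prove positive results for finite groups under additional hypotheses.

Part (d) applies to any finite set of the manifolds that [BDK] obtain from $\mathbb{RP}^4\#\mathbb{RP}^4$ by the action of UNil. We do not decide whether those manifolds are smoothable without stabilization.

The proof has two ingredients. First, connected sum with the 0-trace $C$ of the Borromean rings substitutes for the Whitney trick, although $C$ has zero intersection form. Second, Davis's reflection trick embeds $C$ in a closed manifold $B$ in which all 2-spheres still have zero intersection numbers. Half of the second cohomology of $B$ is then controlled by its fundamental group, and this yields cancellation.

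## 2. Conventions and quoted results

Manifolds are compact and connected unless the context says otherwise. Cobordisms between manifolds with boundary are products along the boundary. Connected sums are interior sums, and $M^\circ$ is $M$ minus an open ball. A cobordism can be summed with $M\times I$ along an arc joining its ends. This preserves h-cobordisms, s-cobordisms and formal smoothness.

We use topological transversality, normal bundles, immersions, uniqueness of embedded balls, and 5-dimensional handle decompositions [FQ, Chapters 8–9]. We also use the following results.

**(F1) Freedman–Quinn theory** [FQ, 7.1A, 10.1, 10.7A, 11.1A]. Virtually abelian groups are good.

- A 5-dimensional s-cobordism with good fundamental group is a topological product.
- An isometry between the intersection forms of closed simply connected 4-manifolds with equal $\mathrm{ks}$ is induced by a homeomorphism.
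- A closed orientable 4-manifold with $\pi_1=\mathbb Z$ and $\chi=0$ is homeomorphic to $S^3\times S^1$.
- Let $N$ be a closed 4-manifold and $P\lhd\pi_1N$ a finitely normally generated perfect subgroup with good quotient. Then there is a *plus construction*: a cobordism $(V;N^+,N)$ with $\pi_1V=\pi_1N/P$ such that $N^+\to V$ is a simple homotopy equivalence.

**(F2) Smoothing theory** [KS, Essays IV–V]. A formally smooth 5-dimensional cobordism between smooth manifolds is smoothable relative to its boundary. Through degree 6, the only nonzero homotopy group of $\mathrm{TOP}/\mathrm O$ is $\pi_3=\mathbb Z/2$. Obstruction theory and Poincaré duality therefore give:

> **(E)** A formal smoothing of the boundary of a simply connected 5-manifold extends over it. Two formal smoothings of a simply connected 4-manifold that agree on the boundary are homotopic relative to it.

Indeed, in both cases the obstruction lies in $H_1(-;\mathbb Z/2)$.

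**(F3) Sum-stable smoothing** [LS], [FQ, §8.6]. If $X$ is formally smooth, then for some $r$ the resulting formal smoothing of $X\#r(S^2\times S^2)$ is induced by a smooth structure.

**Surgery on annuli.** Let $(W;N,N')$ be a 5-dimensional cobordism. Let $c\subset N$ and $c'\subset N'$ be unions of disjoint orientation-preserving circles, lying in smooth summands and joined in pairs by homotopies in $W$.

By [FQ, §8.2] and [KS], the given smooth structures extend over the complement of a 1-dimensional submanifold of $W$. General position thus turns the homotopies into disjoint embedded annuli $A$. Any normal framing of $c$ extends over $A$. Replacing each neighbourhood $S^1\times D^3\times I$ by $D^2\times S^2\times I$ gives a cobordism $(W_1;N_1,N_1')$ with these properties:

- The fundamental groups of $W_1,N_1,N_1'$ are obtained from those of $W,N,N'$ by killing the circles.
- With $\mathbb Z[\pi_1W_1]$ coefficients, $C_*(W_1,N_1)$ is simple chain equivalent to $C_*(W,N)$, by excision.
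- If $W$ is formally smooth, compatibly with the smooth summands, then so is $W_1$, by (E).

## 3. The manifolds $C$ and $B$

Let $C$ be $D^4$ with three 0-framed 2-handles attached along the Borromean rings. It is simply connected and parallelizable, its intersection form is zero, and $H_3(C)=0$. It has an orientation-reversing diffeomorphism, because the Borromean rings are amphichiral.

Replacing two of the 2-handles by dotted circles gives the standard diagram of $T^2\times D^2$ [GS]. Hence $\partial C=T^3$, and $C$ is obtained from $T^2\times D^2$ by surgery on two framed circles representing generators $\alpha,\beta$ of $\pi_1T^2$.

We apply the reflection construction of Davis [Da]. Choose a smooth flag triangulation of $\partial C$, with vertex set $J$. The dual 3-cells $C_j$, $j\in J$, make $C$ a manifold with corners. Let $G$ be the right-angled Coxeter group generated by involutions $s_j$, where $s_i$ and $s_j$ commute when $i$ and $j$ are adjacent. Put
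$$\widetilde B=(G\times C)/\!\sim,\qquad (g,x)\sim(gs_j,x)\ \text{ for }x\in C_j .$$

By [Da, §§8, 10, 17], $\widetilde B$ is a noncompact smooth manifold with a smooth proper $G$-action. Its chambers $gC$ can be ordered so that each meets the union of its predecessors in a 3-ball in its boundary. The group $\Gamma=\ker(G\to(\mathbb Z/2)^J)$ acts freely. Define
$$B=\widetilde B/\Gamma .$$

**Lemma 3.1.**

(B1) *$B$ is closed and stably parallelizable, has an orientation-reversing diffeomorphism, and contains a smooth copy of $C$.*

(B2) *Any two spherical classes in $H_2(B;\mathbb Z)$ have intersection number zero.*

(B3) *$\pi_1B=\Gamma$, and this group is one-ended.*

*Proof.* Each $s_j$ induces an orientation-reversing diffeomorphism, and a slightly shrunken chamber is a copy of $C$. If $\rho_j\ge0$ is a defining function for the face $C_j$, then
$$B\cong\{(x,y)\in C\times\mathbb R^J : y_j^2=\rho_j(x)\text{ for all }j\}.$$
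This is a regular level set in the product of $\mathbb R^J$ with an open thickening of $C$. So $B$ is stably parallelizable.

The ordering of the chambers shows that $\widetilde B$ is simply connected, that $H_3(\widetilde B)=0$, and that $H_2(\widetilde B)=\bigoplus_gH_2(gC)$. Classes in different chambers have disjoint representatives, and the form on each chamber is zero. So all intersection numbers in $\widetilde B$ vanish, which gives (B2).

Finally $H^1_c(\widetilde B)\cong H_3(\widetilde B)=0$, so $\widetilde B$ has one end. ∎

We pass from $X\#kC$ to $X\#kB$ by *capping*, that is, by gluing $B\setminus\operatorname{int}C$ to each boundary torus.

## 4. A substitute for the Whitney trick

**Lemma 4.1.** *A link in $S^3$ with all pairwise linking numbers zero bounds disjoint smooth discs in $D^4\#kC$ for some $k$.*

*Proof.* By Matveev [Ma] and Murakami–Nakanishi [MN], such a link is obtained from the unlink by $\Delta$-moves. A $\Delta$-move is a band sum with a split copy of the Borromean rings, using one band for each ring.

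The three rings bound disjoint discs in $C^\circ$, namely the cores of the 2-handles. Hence two links related by a $\Delta$-move cobound disjoint annuli in $(S^3\times I)\#C$. Stack these annuli and cap off the unlink. ∎

**The Borromean move.** Let $F$ be a generically immersed finite union of spheres in a 4-manifold $N$, which may be noncompact. Suppose that some of its double points are grouped into algebraically cancelling pairs over $\mathbb Z[\pi_1N]$.

Choose disjoint Whitney circles for these pairs, avoiding the other double points. The circles bound immersed discs. Push the double points of these discs off over their boundaries. This gives disjoint embedded discs $\Delta_j$ with interiors transverse to $F$. Their interiors may meet $F$, and we impose no framing condition.

A small regular neighbourhood $D_j$ of $\Delta_j$ is a ball meeting $F$ in embedded discs. Two of these contain the Whitney arcs and intersect twice, with opposite signs. There is one more disc for each point of $F\cap\operatorname{int}\Delta_j$, and there are no other intersections. So the link $F\cap\partial D_j$ has zero linking numbers.

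Replace $D_j$ by $D_j\#k_jC$, and replace $F\cap D_j$ by the disjoint discs of Lemma 4.1. The result is a union of spheres $F^*\subset N\#kC$ with the following properties:

- $F^*$ agrees with $F$ outside the balls $D_j$.
- Its double points are exactly the unpaired double points of $F$.
- In the universal cover, the homology class of each sphere changes only by classes carried by copies of $C$.

The classes carried by copies of $C$ are orthogonal to everything, so no homological intersection number changes. In particular, a component with homological self-intersection zero that is embedded after the move has trivial normal bundle. The move works in both the smooth and the topological category.

**Proposition 4.2.** *If $X$ and $X'$ are smoothly s-cobordant, then $X\#kC$ and $X'\#kC$ are diffeomorphic relative to the boundary for some $k$. The same holds topologically.*

*Proof.* Call two families of disjoint embedded spheres with trivial normal bundles *dual* if the $i$-th sphere of one meets the $j$-th sphere of the other transversely in $\delta_{ij}$ points. Surgeries on dual families give the same manifold, since both replace the same punctured copies of $S^2\times S^2$ by balls.

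The s-cobordism $W$ has a handle decomposition with only 2- and 3-handles and with identity boundary matrix [FQ, §7.1]. Let $N$ be the middle level. Let $a=\{a_i\}$ be the belt spheres of the 2-handles, and $a'=\{a'_i\}$ the attaching spheres of the 3-handles. Their equivariant intersection numbers are $\lambda(a_i,a'_j)=\delta_{ij}$. Surgery on $a$ gives $X$, and surgery on $a'$ gives $X'$.

Since $\pi_2(W,X)=0$, the cores of the 2-handles are homotopic rel boundary to discs in $X$. These discs can be made disjoint and embedded by pushing double points off their boundaries. Each disc, together with its core, forms a sphere that is null-homotopic in $W$, so $w_2$ vanishes on it. Each 2-handle therefore creates an untwisted summand $S^2\times S^2$. Thus $a$ has a dual family $b$. Symmetrically, $a'$ has a dual family $b'$.

Pair the excess intersections of $F=a\cup a'$ and choose discs $\Delta_j$ as above. Each $\Delta_j$ has one edge on $a$ and one on $a'$. Push all intersections of $b$ with $\Delta_j$ off across the $a'$-edge, along arcs in $\Delta_j$ that miss $a$. This is an isotopy of $b$, and $b$ remains dual to $a$. Likewise push $b'$ off across the $a$-edges.

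Now perform the Borromean move on $F$, using balls $D_j$ that miss $b\cup b'$. In $N\#kC$ we obtain four families
$$b,\qquad a^*,\qquad a'^*,\qquad b',$$
each dual to the next. So surgery on $b$ and surgery on $b'$ give the same manifold. These surgeries give $X\#kC$ and $X'\#kC$ respectively. ∎

**Proposition 4.3.** *Let $e_i,f_i$ $(1\le i\le r)$ be immersed spheres in a smooth 4-manifold $N$, possibly noncompact. Suppose that $\lambda(e_i,e_j)=0$, $\mu(e_i)=0$ and $\lambda(e_i,f_j)=\delta_{ij}$, where $\mu$ is Wall's self-intersection number. Then some $N\#kC$ contains disjoint smoothly embedded spheres $S_i$ with trivial normal bundles such that:*

- *$[S_i]=[e_i]$ modulo classes carried by the copies of $C$;*
- *removing the $S_i$ does not change the fundamental group.*

*Proof.* By Casson's finger-move lemma [FQ, §1.5], regular homotopies arrange that $e_i\cap f_j$ consists of $\delta_{ij}$ points. Pair all the double points of $\bigcup e_i$, and perform the Borromean move on $F=\bigcup e_i\cup\bigcup f_j$. Put $S_i=e_i^*$. The immersed sphere $f_j^*$ meets $\bigcup S_i$ in a single point, which lies on $S_j$. So every meridian is null-homotopic in the complement. ∎

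**Proof of Theorem A(4).** Attach $r$ trivial 2-handles to $X\times I$. The upper boundary is $X\#r(S^2\times S^2)$, with belt spheres $a_i$ and duals $b_i$. Given $(m_{ij})\in GL_r(\mathbb Z[\pi_1X])$, put $e_i=\sum_jm_{ij}b_j$. The inverse matrix supplies algebraic duals $f_j$, so Proposition 4.3 applies.

Sum the cobordism with $kC\times I$ and attach 3-handles along the $S_i$. The relative chain complex is given by $(m_{ij})$, and both ends include by $\pi_1$-isomorphisms. By duality the result is an h-cobordism, with torsion represented by $(m_{ij})$ up to the sign convention. Now cap. ∎

**Proof of Theorem A(3).** Put $R=r(S^2\times S^2)$, with standard hyperbolic basis $e_i,f_i$. By (F3), choose a smooth structure on $X\#R$ inducing the given formal smoothing.

The open subset $\operatorname{int}R^\circ$ is then a simply connected smooth manifold. Represent $e_i,f_i$ there by smooth immersions, adding cusps so that $\mu(e_i)=0$. Apply Proposition 4.3 inside this subset, and do surgery on the resulting spheres $S_i$. We obtain a smooth manifold which is topologically $X\#C'$, where $C'$ is the simply connected result of surgery on $S_i\subset R\#kC$.

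Attach to $kC\times I$ trivial 2-handles with belt spheres in the classes $f_j$, and then 3-handles along the $S_i$. Since $S_i\cdot f_j=\delta_{ij}$, this is a simply connected topological h-cobordism from $kC$ to $C'$. By (F1), $C'$ is homeomorphic to $kC$ rel boundary. We may arrange that the homeomorphism fixes the ball used to sum with $X$.

Capping gives a smooth structure on $X\#kB$. It induces the prescribed formal smoothing outside the simply connected piece $(kC)^\circ$, and hence everywhere by (E). Further copies of $B$ can be added smoothly. ∎

## 5. Cancellation

Let $B'$ be a second copy of $B$.

**Proposition 5.1.** *Let $W$ be a topological h-cobordism from $N=X\#B$ to $N'=X'\#B'$. Suppose that $\Gamma=\pi_1B$ and $\pi_1B'$ have conjugate images in $\Pi=\pi_1W$. Then there is an h-cobordism $U$ from $X$ to $X'$ such that:*

- *$\pi_1U=\Pi/\langle\!\langle\Gamma\rangle\!\rangle$, compatibly with the inclusions of the ends;*
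- *$\tau(U,X)$ is the image of $\tau(W,N)$;*
- *if $X,X'$ are formally smooth and $W$ is a formally smooth cobordism, then so is $U$.*

*Proof.* Choose base paths so that the two images of $\Gamma$ coincide. Then
$$\Pi=\pi*\Gamma=\pi'*\Gamma,\qquad \pi=\pi_1X,\quad \pi'=\pi_1X'.$$
Both $\pi$ and $\pi'$ map isomorphically onto $\Pi/\langle\!\langle\Gamma\rangle\!\rangle$. Let $\Lambda$ be the integral group ring of this quotient.

Let $W_\Gamma\to W$ be the cover corresponding to $\Gamma$. The base paths give lifts of $B^\circ$ and $B'^\circ$ to $W_\Gamma$ that induce isomorphisms on $\pi_1$. The coefficient system $\Lambda$ is constant on $W_\Gamma$, and we use these lifts to trivialize it over $B^\circ$ and $B'^\circ$.

**Step 1: kill $\Gamma$.** Choose disjoint circles $c\subset B^\circ$ representing generators of $\Gamma$. Choose circles $c'\subset B'^\circ$ homotopic to them in $W_\Gamma$. Frame $c$ so that surgery on it turns $B$ into a spin manifold $Q$.

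Project the homotopies to $W$ and do surgery on the resulting annuli $A$. This gives an h-cobordism $W_1$ from $X\#Q$ to $X'\#Q'$, whose torsion $\tau$ is the image of $\tau(W,N)$. The manifolds $Q$ and $Q'$ are smooth and simply connected. They have signature zero and equal Euler characteristics. The h-cobordism induces an isomorphism
$$\phi:H_2(X;\Lambda)\oplus(\Lambda\otimes H_2Q)\longrightarrow H_2(X';\Lambda)\oplus(\Lambda\otimes H_2Q')$$
that preserves intersection forms up to an overall sign.

**Step 2: choose a Lagrangian.** Let $S\subset H_2Q$ be generated by the spherical classes of $B^\circ\setminus c$. By (B2), $S$ is isotropic. The form of $Q$ is even and unimodular of signature zero. So it has a hyperbolic basis $e_1,f_1,\dots,e_n,f_n$ with $S\subset\langle e_1,\dots,e_n\rangle$.

The subgroup $S$ contains the belt spheres of the surgeries on $c$. Each $e_i$ is orthogonal to these, so it is the image of a class $x_i\in H_2(B^\circ\setminus c)$. Any sphere in $B$ can be moved into $B^\circ\setminus c$. Hence $x_i$ has intersection number zero with every sphere in $B$.

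**Step 3: $\phi(1\otimes e_i)=1\otimes e_i'$ for some $e_i'\in H_2Q'$.** The exterior of $A$ is an h-cobordism between the exteriors of $c$ and $c'$. Under Poincaré duality, the induced isomorphism
$$H_2(N\setminus c;\Lambda)\cong H_2(N'\setminus c';\Lambda)$$
corresponds, up to sign, to the restriction isomorphisms
$$H^2(N,c;\Lambda)\xleftarrow{\ \cong\ }H^2(W,A;\Lambda)\xrightarrow{\ \cong\ }H^2(N',c';\Lambda).$$

Let $u\in H^2(W,A;\Lambda)$ correspond to $1\otimes x_i$. Its restriction to $X^\circ$ is zero. Its restriction to $(B^\circ,c)$ is *integral*, meaning that it has coefficients in $\mathbb Z\cdot1\subset\Lambda$. The module $\pi_2W=\pi_2N$ is generated by $\pi_2X^\circ$ and $\pi_2B^\circ$, so by Step 2 the class $u$ vanishes on $\pi_2W$.

We first show that $u|_{X'^\circ}=0$. The sequence
$$0\to H^2(\Pi;\Lambda)\to H^2(W;\Lambda)\to\operatorname{Hom}(\pi_2W,\Lambda)$$
is exact. So the image of $u$ in $H^2(W;\Lambda)$ comes from a class $v\in H^2(\Pi;\Lambda)$. The same sequence for $X^\circ$ shows that $v|_\pi=0$.

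Write $\pi'$ as the free product of a free group and nontrivial freely indecomposable groups $G_j\not\cong\mathbb Z$. By Kurosh's theorem, each $G_j$ is conjugate into $\pi$ or into $\Gamma$. The second case is impossible, because $G_j$ injects into $\Pi/\langle\!\langle\Gamma\rangle\!\rangle$. Thus $v$ vanishes on each $G_j$. Since $H^2(\pi';\Lambda)=\bigoplus_jH^2(G_j;\Lambda)$, we get $v|_{\pi'}=0$, and so $u|_{X'^\circ}=0$.

Next we show that $u|_{(B'^\circ,c')}$ is integral. By construction, $A$ lifts to annuli in $W_\Gamma$ joining the chosen lifts of $c$ and $c'$. Evaluation of $u$ gives a homomorphism
$$H_2(W_\Gamma,c)=H_2(W_\Gamma,A)\to\Lambda .$$
Since $B^\circ\to W_\Gamma$ is a $\pi_1$-isomorphism, the Hurewicz theorem shows that $\pi_2W_\Gamma\to H_2(W_\Gamma,B^\circ)$ is onto. Hence $H_2(W_\Gamma,c)$ is generated by spherical classes and the image of $H_2(B^\circ,c)$.

So the homomorphism is integer-valued, in particular on $H_2(B'^\circ,c')$. The circles $c'$ generate $H_1B'$, so $H_1(B'^\circ,c')$ is free abelian. The universal coefficient theorem now shows that $u|_{(B'^\circ,c')}$ is integral.

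By Mayer–Vietoris, $u|_{(N',c')}$ is determined by these two restrictions. It is therefore dual to $1\otimes x_i'$ for some $x_i'\in H_2(B'^\circ\setminus c')$. This proves Step 3.

**Step 4: remove $Q$ and $Q'$.** The classes $e_i'$ satisfy $e_i'\cdot e_j'=0$. The components of the classes $\pm\phi(1\otimes f_j)$ in $1\otimes H_2Q'$ are dual to them, and $H_2Q'$ has rank $2n$. So the form of $Q'$ is a sum of blocks $\left(\begin{smallmatrix}0&1\\1&\epsilon_i\end{smallmatrix}\right)$ with first basis vectors $e_i'$.

By (F1), $Q'$ is homeomorphic to a connected sum of $S^2$-bundles over $S^2$ with fibres $e_i'$. Likewise $Q\cong n(S^2\times S^2)$, with $e_i,f_i$ the standard spheres.

Let $T$ and $T'$ be the traces of the surgeries on the $e_i$ and on the $e_i'$. Then $U_0=T\cup W_1\cup T'$ is a cobordism from $X$ to $X'$. Here $T$ is the boundary sum of $X\times I$ with $n$ copies of $S^2\times D^3$. In the $i$-th copy, $e_i=\mathrm{pt}\times\partial D^3$, and we represent $f_i$ by $S^2\times0$.

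Let $U$ be the result of surgery on the spheres $f_i\subset\operatorname{int}U_0$, and let $Z$ be the trace of this surgery. Up to simple homotopy, $Z$ is obtained from $U_0$ by attaching 3-cells along the $f_i$. It is also obtained from $U$ by attaching $n$ dual 3-cells.

Build $Z$ from $X$ in three stages:

1. Add $T$ and the 3-cells along the $f_i$. This is a simple homotopy equivalence.
2. Add $W_1$. This is a homotopy equivalence with torsion $\tau$.
3. Add $T'$. This attaches 3-cells along the $e_i'$.

By Step 3 and the Hurewicz theorem, $e_i'$ is homotopic in $W_1$ to $e_i$, which bounds $\mathrm{pt}\times D^3$. That ball, the homotopy, and the 3-cell on $e_i'$ form a map $\Sigma_i:S^3\to U_0$. These maps give a homotopy equivalence
$$X\vee\bigvee_nS^3\longrightarrow Z$$
with torsion $\tau$.

On the other hand, $\Sigma_i$ meets $\bigcup_jf_j$ transversely in one point, which lies on $f_i$. So it passes once over the $i$-th dual 3-cell and misses the others. Therefore the same maps give a simple homotopy equivalence
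$$U\vee\bigvee_nS^3\longrightarrow Z .$$

It follows that $X\to U$ is a homotopy equivalence with torsion $\tau$. The inclusion $X'\to U$ is a $\pi_1$-isomorphism, so it is a homotopy equivalence by duality.

Finally, apart from the products $X^\circ\times I$ and $X'^\circ\times I$, every 5-dimensional piece that we glued in is simply connected. So formal smoothings extend at every stage, by (E). ∎

**Proof of Theorem A(2).** One direction is given by summing with $B\times I$. For the other, let $W$ be an h-cobordism from $X\#B$ to $X'\#B'$. Let $\gamma,\gamma'$ be the conjugacy classes of the subgroups $\pi_1B,\pi_1B'$ in $\pi_1W$. If $\gamma=\gamma'$, apply Proposition 5.1.

Suppose $\gamma\ne\gamma'$. Both subgroups are one-ended free factors. By Kurosh's theorem, $\pi_1B$ is then conjugate into $\pi_1X'$, and $\pi_1B'$ is conjugate into $\pi_1X$.

Sum $W$ with $B''\times I$, where $B''$ is a third copy of $B$, with class $\gamma''$. This gives an h-cobordism $W^+$ from $X\#B\#B''$ to $X'\#B'\#B''$. Let $\sigma$ and $\sigma'$ be automorphisms of its two ends that exchange the two copies of $B$. Each can be taken to be a diffeomorphism of $D^4\#B\#B$ rel boundary, extended by the identity. On $\{\gamma,\gamma',\gamma''\}$ they act as the transpositions $(\gamma\ \gamma'')$ and $(\gamma'\ \gamma'')$.

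Stack $W^+$, its reverse, and $W^+$ again. Glue first by $\sigma'$ and then by $\sigma$, and reparametrize the final end by $\sigma'$. The resulting h-cobordism induces the permutation
$$(\gamma'\ \gamma'')(\gamma\ \gamma'')(\gamma'\ \gamma'')=(\gamma\ \gamma').$$
So it matches $B$ with $B'$ and $B''$ with $B''$. It is an s-cobordism if $W$ is, and it is formally smooth if $W$ is. Apply Proposition 5.1 twice.

This proves the topological and formally smooth cases. The smooth case follows by (F2). ∎

**Proof of Theorem A(1).** If $X$ and $X'$ are s-cobordant, apply Proposition 4.2 and cap. Conversely, a diffeomorphism or homeomorphism $X\#kB\cong X'\#kB$ gives an s-cobordism in the same category. Apply Theorem A(2) to it $k$ times. ∎

## 6. Proof of Theorem B

For (a) we need one value of $k$ that works for infinitely many manifolds. A direct construction gives $k=1$. The use of $\rho$-invariants follows [KwS], and the use of the Poincaré sphere times a circle follows Scharlemann [Sch].

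Let $Y$ be a closed oriented 3-manifold with elements $g,h\in\pi_1Y$ satisfying:

> (∗) The normal closure $P$ of $[g,h]$ contains $g$ and $h$, and $H=\pi_1Y/P$ has order at most 2.

Then $P$ is perfect, so the $H$-cover of $Y$ is a homology sphere. The group $\pi=H\times\mathbb Z$ is good, and $\mathrm{Wh}(\pi)=0$.

Let $(V_Y;X_Y,Y\times S^1)$ be the plus construction for $P$. By duality, $H_*(V_Y,Y\times S^1;\mathbb Z\pi)=0$. Hence the formal smoothing of $Y\times S^1$ extends over $V_Y$. We give $X_Y$ the induced formal smoothing.

**Lemma 6.1.** *There is a smooth manifold $M_Y$ that is both homeomorphic and formally smoothly h-cobordant to $X_Y\#B$.*

*Proof.* Sum $V_Y$ with $T^2\times D^2\times I$. Since $g$ and $h$ die in $V_Y$, the circles $\alpha,\beta$ in $X_Y\#(T^2\times D^2)$ are homotopic to circles representing $\alpha g^{-1},\beta h^{-1}$ in $(Y\times S^1)\#(T^2\times D^2)$.

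Do surgery on the two annuli, using the framings of $\alpha,\beta$ that produce $C$. The result is a formally smooth cobordism from $X_Y\#C$ to a smooth manifold $M'$ with
$$\pi_1M'=\frac{(\pi_1Y\times\mathbb Z)*\langle\alpha,\beta\mid[\alpha,\beta]\rangle}{\alpha=g,\ \beta=h}=\pi .$$
Both ends include by $\pi_1$-isomorphisms, and the relative chain complexes over $\mathbb Z\pi$ are acyclic. So this is an s-cobordism, and it is a topological product by (F1). Cap it to obtain $M_Y$. ∎

The next lemma is Novikov's codimension-one signature argument.

**Lemma 6.2.** *Suppose that $X_Y$ and $X_{Y'}$ are h-cobordant. Then there is a spin cobordism $F$ from $Y$ to $\pm Y'$, over which the $H$-covers extend, such that both $F$ and its $H$-cover have signature zero. If the h-cobordism is formally smooth, $F$ can be taken smooth.*

*Proof.* Glue $V_Y$ and $V_{Y'}$ to the h-cobordism. We get a cobordism $Z$ from $Y\times S^1$ to $Y'\times S^1$ with $\pi_1Z=\pi$, in which both inclusions are $\mathbb Z\pi$-homology equivalences. In particular $Z$ is spin. In the formally smooth case it is smoothable by (F2).

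After possibly reflecting one circle, the projections of the ends to $S^1$ extend over $Z$. Let $F$ be a transverse preimage of a point. It lifts to the infinite cyclic cover and divides it into two parts $Z_-$ and $Z_+$.

The infinite cyclic cover has the rational homology of $S^3$. By Mayer–Vietoris, the map
$$H_2(F;\mathbb Q)\to H_2(Z_-;\mathbb Q)\oplus H_2(Z_+;\mathbb Q)$$
is onto. So $H_2(F;\mathbb Q)$ is the sum of the kernels of its two components. Both kernels are isotropic, and hence $F$ has signature zero. The same argument in the universal cover of $Z$ applies to the $H$-cover of $F$. ∎

**Proof of (a).** For $n\ge1$, let $Y_n$ be $+2$-surgery on the torus knot $T(3,6n+1)$. Its fundamental group is a quotient of $\langle x,y\mid x^3=y^{6n+1}\rangle$ and has abelianization $\mathbb Z/2$.

Put $g=x^2$, $h=y^2$ and $z=x^3$. Then $z$ is central, $x=zg^{-1}$ and $y=zh^{-3n}$. So killing $[g,h]$ abelianizes the group, and (∗) holds with $H=\mathbb Z/2$.

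The standard degree-one map from the knot exterior to a solid torus extends to a degree-one map $Y_n\to\mathbb{RP}^3$. On double covers this is a degree-one map of homology spheres. Therefore $Y_n\times S^1\to\mathbb{RP}^3\times S^1$ is a $\mathbb Z\pi$-homology equivalence.

By the universal property of the plus construction, it induces a homotopy equivalence $X_{Y_n}\to\mathbb{RP}^3\times S^1$. This is simple because $\mathrm{Wh}(\pi)=0$. Summing with the identity of $B$ shows that $M_{Y_n}$ is simple homotopy equivalent to $(\mathbb{RP}^3\times S^1)\#B$.

Recall the $\rho$-invariant of a 3-manifold $Y$ with a double cover. If $r$ copies of $Y$ bound an oriented manifold $F$ over which the cover extends to $\widetilde F$, then
$$\rho(Y)=\tfrac1r\big(\operatorname{sign}\widetilde F-2\operatorname{sign}F\big).$$
We may take $F$ topological, because signature is multiplicative in finite covers of closed oriented topological manifolds.

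For $+2$-surgery on a knot $K$, the formula of Casson and Gordon [CG, Lemma 3.1] gives $|\rho|=|\sigma(K)|$. The signature of $T(3,6n+1)$ is $-8n$, so $|\rho(Y_n)|=8n$.

Suppose $M_{Y_n}$ and $M_{Y_m}$ are topologically h-cobordant. By Lemma 6.1 and Theorem A(2), so are $X_{Y_n}$ and $X_{Y_m}$. Lemma 6.2 then gives $\rho(Y_n)=\pm\rho(Y_m)$, so $n=m$. ∎

**Proof of (b).** Let $Y$ be the Poincaré homology sphere. Its fundamental group is perfect and has two generators $g,h$, so (∗) holds with $H=1$. By (F1), $X_Y$ is homeomorphic to $S^3\times S^1$. Thus $M_Y$ is homeomorphic to $(S^3\times S^1)\#B$.

Suppose these two manifolds were smoothly h-cobordant. By Lemma 6.1 and Theorem A(2), $X_Y$ would be formally smoothly h-cobordant to the standard $S^3\times S^1$. By Lemma 6.2 with $Y'=S^3$, the manifold $Y$ would bound a smooth spin 4-manifold of signature zero. Since $Y$ also bounds the $E_8$ plumbing, this contradicts Rokhlin's theorem. ∎

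**Proof of (c).** The main theorem of [KPR] provides closed orientable topological 4-manifolds $X_1,\dots,X_n$ that are simple homotopy equivalent and h-cobordant, but pairwise not s-cobordant. They are homotopy equivalent to the product of a lens space and a circle. So they are spin with signature zero, and $\mathrm{ks}(X_i)=0$.

Choose a formal smoothing of $X_1$. Extend it over an h-cobordism from $X_1$ to each $X_i$, and give $X_i$ the induced formal smoothing. By Theorem A(3), for some common $k$ these formal smoothings are induced by smooth structures $M_i$ on $X_i\#kB$.

The $M_i$ are simple homotopy equivalent and formally smoothly h-cobordant. By (F2) they are smoothly h-cobordant. By Theorem A(2), no two are topologically s-cobordant. ∎

**Proof of (d).** Smoothability is Theorem A(3). If $X_i\#kB\cong X_j\#kB$, then $X_i$ and $X_j$ are s-cobordant by Theorem A(1), and hence homeomorphic by (F1). ∎
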